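\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{\bf Normalization of global holomorphic maps\\ at resonant fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\sc Abstract.} Let $f$ be an endomorphism of $\PP^n$ of degree at least two, or a regular polynomial automorphism of $\C^n$, and let $p$ be an elliptic fixed point. We prove that $f$ has a convergent Poincar\'e--Dulac normalization at $p$ if and only if it is holomorphically conjugate near $p$ to a diagonal linear map. Thus a non-trivial resonant term or a Jordan block always forces divergence, whatever the arithmetic of the eigenvalues. For arbitrary entire or rational maps the same holds, unless $p$ lies on an entire curve which is rotated by an iterate of $f$. We also solve the normalization problem at all non-parabolic fixed points of H\'enon maps, reducing it to linearization outside the two classical cases of convergence.
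\end{quote}

\section{Introduction}

Let $f$ be a germ of biholomorphism of an $n$-dimensional complex manifold with a fixed point $p$, and let $\lambda_1,\dots,\lambda_n\in\C^*$ be the eigenvalues of $\dd f_p$. The local dynamics of $f$ is best understood when a holomorphic change of coordinates makes $f$ linear (see [A] for a survey). The first obstruction comes from the \emph{resonances}, that is, the relations
$$\lambda^K=\lambda_1^{K_1}\cdots\lambda_n^{K_n}=\lambda_j,\qquad K\in\N^n,\quad |K|\ge2.$$
When such a relation holds, the monomial $z^K$ in the $j$-th coordinate is called \emph{resonant}, and in general it cannot be removed.

\begin{definition}
A map $g$ of $(\C^n,O)$, formal or convergent, is in \emph{Poincar\'e--Dulac normal form} if $\dd g_O$ is in Jordan form and all its non-linear monomials are resonant. The second condition says that $g$ commutes with $\Lambda=\Diag(\lambda_1,\dots,\lambda_n)$. The germ $f$ is \emph{holomorphically normalizable} at $p$ if it is holomorphically conjugate to a map in normal form.
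\end{definition}

We call $p$ \emph{attracting} if all $|\lambda_j|<1$, \emph{repelling} if all $|\lambda_j|>1$, \emph{parabolic} if all the $\lambda_j$ are roots of unity, and \emph{elliptic} if all the $\lambda_j$ have modulus one and infinite order. For $n=2$, it is a \emph{saddle} if $|\lambda_1|>1>|\lambda_2|$. Three convergence results are classical.

\begin{theorem}[Poincar\'e, Dulac; see {[A]}]\label{PD}
Every germ is formally conjugate to a normal form. At an attracting or repelling fixed point, every germ is holomorphically normalizable.
\end{theorem}

\begin{theorem}[Moser, 1956 {[M1]}]\label{Moser}
A germ of $(\C^2,O)$ with Jacobian identically $1$ and with a saddle at $O$ is holomorphically normalizable, by a change of coordinates with constant Jacobian.
\end{theorem}

Moser's statement concerns real analytic maps, but his proof by majorants applies equally to complex coefficients.

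For the third result, let $\tilde\omega(m)$ be the smallest non-zero value of $|\lambda^K-\lambda_j|$ for $2\le|K|\le m$ and $1\le j\le n$. The \emph{reduced Brjuno condition} of [R1] asks that $\sum_\nu p_\nu^{-1}\log\tilde\omega(p_{\nu+1})^{-1}<\infty$ for some integers $1=p_0<p_1<\cdots$. By Baker's theorem [Ba], it holds whenever the eigenvalues are algebraic numbers.

\begin{theorem}[R\"ussmann {[R\"u2]}, Raissy {[R2]}]\label{RR}
If $\dd f_p$ is diagonalizable, its eigenvalues satisfy the reduced Brjuno condition, and $f$ is formally linearizable, then $f$ is holomorphically linearizable.
\end{theorem}

For the class of quasi-Brjuno fixed points, Raissy [R1] showed that linearizability is equivalent to the existence of an osculating invariant manifold on which $f$ is linearizable. These results leave open what happens when $f$ is not formally linearizable, or when $\dd f_p$ is not diagonalizable. One then expects divergence. Brjuno [Br] proved, for vector fields, that suitable non-linear normal forms always arise from some germ whose normalizations diverge. For Jordan blocks we have the following result (see also [DG]).

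\begin{theorem}[Yoccoz, 1995 {[Y]}]\label{Yoccoz}
Let $A\in GL(n,\C)$ have non-resonant eigenvalues and a non-trivial Jordan block with eigenvalue of modulus one. Then some germ with differential $A$ is not holomorphically linearizable.
\end{theorem}

Divergence is also known to be generic in many situations [S, R\"u1, PM]. Results of this kind do not decide the question for a given map. That has been done for particular examples, such as the area preserving polynomial maps of [M2]. In this paper we prove that, for the maps usually studied in holomorphic dynamics, the expected divergence at elliptic points occurs without any exception.

\begin{definition}
A \emph{global map} is either a holomorphic self-map $f$ of $X=\C^n$, or a rational self-map $f$ of a projective manifold $X$. Its fixed points are always assumed to be points near which $f$ is a local biholomorphism.
\end{definition}

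\begin{definition}
A \emph{rotation curve} through the fixed point $p$ is a non-constant holomorphic map $\gamma\colon\C\to X$ such that $\gamma(0)=p$ and
$$f^N(\gamma(t))=\gamma(\lambda t)$$
near $t=0$, for some $N\ge1$ and some $\lambda$ of modulus one and infinite order.
\end{definition}

Our main result holds in every dimension and for every pattern of resonances. It has no arithmetic hypothesis.

\begin{theorem}\label{Main}
Let $p$ be an elliptic fixed point of a global map $f$, and assume that no rotation curve passes through $p$. Then $f$ is holomorphically normalizable at $p$ if and only if $\dd f_p$ is diagonalizable and $f$ is holomorphically linearizable at $p$.
\end{theorem}

Rotation curves are easy to exclude. Recall that a \emph{H\'enon map} is a finite composition of maps $(z,w)\mapsto(w,P(w)-az)$, with $a\ne0$ and $\deg P\ge2$. Every polynomial automorphism of $\C^2$ of positive entropy is conjugate to a H\'enon map [FM].

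\begin{corollary}\label{Cor}
Let $p$ be a fixed point of one of the following maps:
\begin{itemize}
\item[(i)] a holomorphic endomorphism of $\PP^n$ of degree at least $2$;
\item[(ii)] a polynomial automorphism of $\C^n$ whose bounded two-sided orbits fill a bounded set, for instance a H\'enon map {\rm[FM]} or any regular automorphism {\rm[Si]};
\item[(iii)] an automorphism of positive entropy of a projective surface, provided that no periodic algebraic curve contains $p$.
\end{itemize}
If $p$ is elliptic, then $f$ is holomorphically normalizable at $p$ if and only if it is holomorphically conjugate near $p$ to a diagonal linear map. For arbitrary $p$, if $\dd f_p$ has a non-trivial Jordan block with eigenvalue of modulus one, then $f$ is not holomorphically linearizable at $p$.
\end{corollary}

For H\'enon maps we can treat saddles as well, by a second argument. It turns out that Theorems \ref{PD} and \ref{Moser} account for all the convergent non-linear normalizations at non-parabolic points.

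\begin{theorem}\label{Henon}
Let $p$ be a non-parabolic fixed point of a H\'enon map $f$. Then $f$ is holomorphically normalizable at $p$ if and only if one of the following holds:
\begin{itemize}
\item[(a)] $p$ is attracting or repelling;
\item[(b)] $p$ is a saddle and the Jacobian of $f$ is a root of unity;
\item[(c)] $\dd f_p$ is diagonalizable and $f$ is holomorphically linearizable at $p$.
\end{itemize}
Under the reduced Brjuno condition, and in particular for maps with algebraic coefficients, one may replace ``holomorphically'' by ``formally'' in {\rm(c)}.
\end{theorem}

\begin{example}
Let $\lambda$ have modulus one and infinite order, say $\lambda=(3+4i)/5$. The map
$$(x,y)\mapsto(\lambda x+x^2,\ \lambda^2y+x^2+y^2)$$
extends to an endomorphism of $\PP^2$. Its normal form at $O$ is the polynomial map $(\lambda x,\lambda^2y+x^2)$, and every normalizing transformation diverges. The H\'enon map
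$$(z,w)\mapsto(w,\ 2\lambda w-\lambda^2z+w^2)$$
has a Jordan block and no resonances at $O$. It is formally linearizable, but not holomorphically linearizable.
\end{example}

\begin{example}
The H\'enon map $(z,w)\mapsto(w,\frac94w-\frac12z+w^4)$ has eigenvalues $2$ and $1/4$ at $O$, so there are no small divisors. In the eigenbasis, its first coordinate contains the resonant monomial $x^3y$. By Theorem \ref{Henon}, all its normalizations at $O$ diverge.
\end{example}

The idea behind Theorem \ref{Main} is the following. A convergent normalization provides a local circle action commuting with $f$; this is the point of view of Zung [Z] and Raissy [R3]. We measure how far the normalizing map can be continued along the complexified orbits of this action. The result is a plurisubharmonic function which, because $f$ is globally defined, cannot increase along the dynamics. A rescaling then shows that its restrictions to certain linear subspaces are annihilated by the leading non-trivial term of the normal form. This is possible only if the function equals $-\infty$ at a non-zero point of such a subspace, and that point yields a rotation curve.

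\medskip
The paper is organized in this way. In Section 2 we construct the plurisubharmonic function. Section 3 contains two lemmas on homogeneous plurisubharmonic functions. In Section 4 we prove Theorem \ref{Main} and Corollary \ref{Cor}. Section 5 deals with resonant saddles, and Section 6 with Theorem \ref{Henon}. In Section 7 we discuss the hypotheses and the questions which remain open.

Throughout, $\|\cdot\|$ is the maximum norm, $S^1$ is the unit circle, and (pluri)subharmonic functions are allowed to be identically $-\infty$.

\section{The radius of extension}

It costs nothing to work with an invariant submanifold instead of a full neighbourhood of $p$. In this section and in Section 4 we are given a global map $f$ with a fixed point $p$, a germ of embedding $\Phi\colon(\C^m,O)\to(X,p)$, and a germ $g$ of $(\C^m,O)$ such that
\begin{equation}\label{conj}
f\circ\Phi=\Phi\circ g,\qquad g\ \text{is in normal form},\qquad O\ \text{is elliptic for}\ g.
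\end{equation}
Let $\Lambda=\Diag(\lambda_1,\dots,\lambda_m)$ be the diagonal part of $\dd g_O$, and put $h=\Lambda^{-1}\circ g$.

Let $T\subset(S^1)^m$ be the closure of the group generated by $\Lambda$, and let $T^0$ be its identity component. Both $g$ and $h$ commute with $T$. Some power $\Lambda^N$ lies in $T^0$, and no $\lambda_j$ is a root of unity. Hence no coordinate is constant on the torus $T^0$, and we can choose \emph{non-zero} integers $w_1,\dots,w_m$ such that
$$\sigma(t)=\Diag(t^{w_1},\dots,t^{w_m})$$
belongs to $T^0$ for $|t|=1$. We call $\sum_iw_iK_i$ the \emph{weight} of $z^K$. Every monomial in the $j$-th coordinate of $g$ or of $h$ has weight $w_j$. Let $V^+$ and $V^-$ be the coordinate subspaces corresponding to the positive and to the negative $w_j$, so that $\C^m=V^+\oplus V^-$.

In the projective case, embed $X$ in a projective space and fix an affine chart containing $p$. Choose polydiscs $P'\subset P$ centred at $O$ such that:
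\begin{itemize}
\item[-] $\Phi$ is holomorphic and injective on $P$, with values in the chart;
\item[-] $g$ is injective on $P'$ and $g(P')\subset P$;
\item[-] $f\circ\Phi=\Phi\circ g$ on $P'$.
\end{itemize}
Put
$$\Omega=\bigcup_{t\in\C^*}\sigma(t)P,\qquad \Omega'=\bigcup_{t\in\C^*}\sigma(t)P'.$$
These are connected $T$-invariant open sets containing $V^+\cup V^-$. The Taylor series of $g$ and $h$ converge on $\Omega'$. They define local biholomorphisms $\Omega'\to\Omega$ which commute with $T$ and with all the $\sigma(t)$.

From now on, the word \emph{extends} means ``extends holomorphically'' if $X=\C^n$. In the projective case it means that each affine coordinate extends meromorphically.

\begin{definition}
Given $z\in\Omega$, choose $r_0>0$ with $\sigma(r_0)z\in P$. The map
$$F(z',t)=\Phi(\sigma(t)z')$$
is holomorphic near $\{z\}\times\{|t|=r_0\}$. The \emph{radius of extension} $R(z)\in(0,\infty]$ is the supremum of the $r>r_0$ such that $F$ extends to $U\times\{r_0\le|t|<r\}$ for some neighbourhood $U$ of $z$.
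\end{definition}

The admissible values of $r_0$ form an interval, so $R(z)$ does not depend on this choice.

We use a classical consequence of the extension theorems of Hartogs and E.~E.~Levi (see [Siu, Chapter 1]). Let $H$ be holomorphic on $U\times\{|t|<1\}$, with $U$ a ball. Let $\rho(z)$ be the supremum of the $r$ such that $H$ extends holomorphically (respectively, meromorphically) to $U'\times\{|t|<r\}$ for some neighbourhood $U'$ of $z$. Then $-\log\rho$ is plurisubharmonic.

\begin{lemma}\label{psi}
The function
$$\psi(z)=\max_{\tau\in T}\bigl(-\log R(\tau z)\bigr)$$
is plurisubharmonic and $T$-invariant on $\Omega$. It satisfies
\begin{equation}\label{props}
\psi(\sigma(t)z)=\psi(z)+\log|t|\quad\text{on }\Omega,\qquad\qquad \psi\circ h\le\psi\quad\text{on }\Omega'.
\end{equation}
\end{lemma}

\begin{proof}
By definition $R(\sigma(t)z)=R(z)/|t|$, so it suffices to check plurisubharmonicity on a ball $U\Subset P$. Write $\Phi=\Phi^++\Phi^-$ in affine coordinates, where $\Phi^+$ collects the monomials of positive weight. For $z\in U$ and some $\eps>0$, the map $\Phi^+(\sigma(t)z)$ is holomorphic for $|t|<1+\eps$, and $\Phi^-(\sigma(t)z)$ is holomorphic for $|t|>1-\eps$. So $R$ is the minimum of the radii $\rho$ of the coordinates of $\Phi^+(\sigma(t)z)$, and $-\log R$ is plurisubharmonic. Since $T$ is compact, the maximum defining $\psi$ exists and is upper semicontinuous. Hence $\psi$ is plurisubharmonic.

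Let $z\in\Omega'$, and take $r_0$ with $\sigma(r_0)z\in P'$. Near $\{z\}\times\{|t|=r_0\}$ we have
$$F(g(z'),t)=f(F(z',t)).$$
The right-hand side extends wherever $F$ does. Indeed, either $f$ is entire, or its affine coordinates are quotients of polynomials whose denominators do not vanish at $p$. As $g$ is a local biholomorphism, we get $R(g(z))\ge R(z)$. Since $g$ commutes with $T$ and $\Lambda\in T$, it follows that $\psi\circ h=\psi\circ g\le\psi$.
\end{proof}

\begin{lemma}\label{finite}
Let $E\subset V^+$ be a coordinate subspace on which $h$ is the identity. If $\psi(x)=-\infty$ for some $x\in E\setminus\{O\}$, then a rotation curve passes through $p$.
\end{lemma}

\begin{proof}
Choose such an $x$ with minimal support $I=\{j:x_j\ne0\}$. Let $w'\in\Z^m$ be such that $\Diag(t^{w'_1},\dots,t^{w'_m})\in T^0$ for $|t|=1$. We claim that $w'$ is proportional to $w$ on $I$.

Otherwise, take $i\in I$ minimizing $w'_i/w_i$, and put $w''=w_iw'-w'_iw$. On $I$ the integers $w''_j$ are non-negative and not all zero, and $w''_i=0$. Let $x(t)\in E$ have coordinates $t^{w''_j}x_j$ for $j\in I$, and $0$ for $j\notin I$. The subharmonic function $t\mapsto\psi(x(t))$ equals $-\infty$ on $S^1$, by $T$-invariance, and therefore at $t=0$. But $x(0)$ is non-zero and has smaller support than $x$. This contradiction proves the claim.

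The vectors $w'$ span the Lie algebra of $T^0$, so $T^0x=\sigma(S^1)x$. Hence $\Lambda^Nx=\sigma(\lambda)x$ for some $\lambda\in S^1$, which necessarily has infinite order.

The germ $\gamma(t)=\Phi(\sigma(t)x)$ is holomorphic at $t=0$ because $x\in V^+$. It is non-constant, and $\gamma(0)=p$. Since $R(x)=\infty$, it extends to a holomorphic map $\C\to X$. In the projective case we use here that the line $\{x\}\times\C$ is not contained in the polar set of the extension of $F$, since $F$ is holomorphic near $\{x\}\times\{|t|=r_0\}$. Finally $g=\Lambda$ on $E$, so $f^N(\gamma(t))=\gamma(\lambda t)$.
\end{proof}

\section{Gauges and vector fields}

\begin{definition}
Let $E=\C^a$, with $a\ge1$, be endowed with positive integer weights $w_1,\dots,w_a$. A \emph{gauge} on $E$ is a plurisubharmonic function $\psi_0$ which is finite at every point of $E\setminus\{O\}$ and satisfies
$$\psi_0(t^{w_1}x_1,\dots,t^{w_a}x_a)=\psi_0(x)+\log|t|.$$
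\end{definition}

A gauge need not be continuous, and the set $\{\psi_0<0\}$ may be unbounded. The next lemma replaces Cartan's uniqueness theorem for such sets. Recall that the first derivatives of a plurisubharmonic function which is not identically $-\infty$ are locally integrable.

\begin{lemma}\label{gauge}
Let $\psi_0$ be a gauge, and let $Z_1,\dots,Z_a$ be polynomials such that $\sum_jZ_j\,\partial\psi_0/\partial x_j=0$ almost everywhere. Then all the $Z_j$ vanish.
\end{lemma}

\begin{proof}
Put $\chi=\exp(-e^{\psi_0})$. We first show that $\|x\|^M\chi$ is integrable for every $M\ge0$. Since $\chi\le1$, only the behaviour at infinity matters.

If a plurisubharmonic function $u$ is finite at a point, then $e^{-u}$ is integrable near that point [H, Theorem 4.4.5]. So for every $c>0$ the function $e^{-c\psi_0}$ is integrable on the compact shell $\Sigma_0$, where
$$\Sigma_l=\bigl\{2^l\le\max_j|x_j|^{1/w_j}\le2^{l+1}\bigr\}.$$
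We have $\chi\le C_c\,e^{-c\psi_0}$. With $W=\sum_jw_j$, homogeneity gives
$$\int_{\Sigma_l}\|x\|^M\chi\le C_{c,M}\,2^{l(MW+2W-c)},$$
and these bounds are summable over $l\ge0$ if $c$ is large.

The function $u\mapsto\exp(-e^u)$ has bounded derivative on $\R$. By the chain rule, $\sum_jZ_j\,\partial\chi/\partial x_j=0$ in the sense of distributions. Let $A$ be a polynomial, and put $B=\sum_j\partial(AZ_j)/\partial x_j$. Since $\overline B$ is antiholomorphic,
$$\chi\,|B|^2=\sum_j\frac{\partial}{\partial x_j}\bigl(\chi\,AZ_j\overline B\bigr).$$
The left-hand side and the functions in parentheses are integrable. Testing against dilates of a cut-off function, we get $\int\chi|B|^2=0$, that is, $B=0$. The choice $A=1$ gives $\sum_j\partial Z_j/\partial x_j=0$, and then the choice $A=x_i$ gives $Z_i=0$.
\end{proof}

The second lemma turns an inequality for a map into an equation for its leading term.

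\begin{lemma}\label{scaling}
On a neighbourhood of $E\times\{O\}$ in $E\times\C^b$, let $\psi$ be plurisubharmonic and let $h$ be a holomorphic map into $E\times\C^b$. Assume that $\psi\circ h\le\psi$ near $E\times\{O\}$, and that $\psi_0=\psi(\cdot,O)$ is a gauge. Put
$$S_\eps(x,y)=(x,\eps^{c_1}y_1,\dots,\eps^{c_b}y_b),$$
where the $c_i$ are positive integers. Suppose that, as $\eps\to0$ in $\C^*$,
$$h_\eps:=S_\eps^{-1}\circ h\circ S_\eps=\Id+\,\eps^kY+O(\eps^{k+1})$$
locally uniformly, where $k\ge1$ and $Y$ is a polynomial map. Then the components of $Y$ along $E$ vanish.
\end{lemma}

\begin{proof}
Put $\psi_\eps=\psi\circ S_\eps$, and regard $\psi_0$ as a function of $(x,y)$ which does not depend on $y$. Let $D$ be any polydisc centred at $O$. For small $\eps$ the functions $\psi_\eps$ are defined and uniformly bounded above on $D$. By upper semicontinuity $\limsup\psi_\eps\le\psi_0$ pointwise, so $\int_D(\psi_\eps-\psi_0)^+\to0$ by dominated convergence. The mean value inequality in $y$ gives $\int_D(\psi_\eps-\psi_0)\ge0$. Therefore $\psi_\eps\to\psi_0$ in $L^1_{\rm loc}$.

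Let $\varphi\ge0$ be a test function. For small $\eps$, the map $h_\eps$ is injective on a fixed neighbourhood of the support of $\varphi$, and $\psi_\eps\circ h_\eps\le\psi_\eps$ there. A change of variables gives
$$\int\psi_\eps\,(\varphi_\eps-\varphi)\le0,\qquad\text{where}\quad\varphi_\eps=(\varphi\circ h_\eps^{-1})\,\bigl|\det\dd(h_\eps^{-1})\bigr|^2.$$
Take $\eps=re^{i\theta}$ with $\theta$ fixed and $r\to0$, and write $z=(x,y)$. The functions $r^{-k}(\varphi_\eps-\varphi)$ are supported in a fixed compact set, and they converge uniformly to
$$-2\re\Bigl(e^{ik\theta}\sum_j\frac{\partial(\varphi Y_j)}{\partial z_j}\Bigr).$$
Consequently
$$\re\Bigl(e^{ik\theta}\int\psi_0\sum_j\frac{\partial(\varphi Y_j)}{\partial z_j}\Bigr)\ge0.$$
As $\theta$ is arbitrary, the integral vanishes. Hence $\sum_{j\le a}Y_j(x,y)\,\partial\psi_0/\partial x_j=0$ almost everywhere. Lemma \ref{gauge} shows that $Y_j(\cdot,y)=0$ for $j\le a$ and almost every $y$, and therefore for every $y$.
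\end{proof}

\section{Elliptic fixed points}

We can now prove the following statement, which for $m=n$ is the non-trivial half of Theorem \ref{Main}.

\begin{theorem}\label{Elliptic}
Let $f$, $\Phi$ and $g$ be as in \eqref{conj}. If no rotation curve passes through $p$, then $g=\Lambda$.
\end{theorem}

\begin{proof}
We have to show that $h=\Id$.

\smallskip
\emph{Step 1: $h$ is the identity on $V^+$ and on $V^-$.} A monomial in the variables of $V^+$ has positive weight, so $h$ preserves $V^+$, and its restriction to $V^+$ is polynomial. A non-linear monomial in the $j$-th coordinate of this restriction only involves variables of weight less than $w_j$. The linear part is unipotent, and triangular on each Jordan block. So we can number the coordinates $x_1,\dots,x_a$ of $V^+$ in such a way that, on $V^+$,
$$h_j(x)=x_j+(\text{a polynomial in }x_1,\dots,x_{j-1}\text{ without constant term}).$$
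The subspaces $E_i=\{x\in V^+:x_1=\dots=x_i=0\}$ are then invariant. We show that $h=\Id$ on $E_i$ by descending induction. This is clear for $i\ge a-1$.

Suppose that $h=\Id$ on $E_i$, with $1\le i\le a-1$. By Lemmas \ref{psi} and \ref{finite}, the restriction of $\psi$ to $E_i$ is a gauge. Write $E_{i-1}=E_i\times\C$, with last coordinate $y=x_i$. If $h$ is not the identity on $E_{i-1}$, then on this space
$$h(x,y)=\bigl(x+y^kZ(x)+O(y^{k+1}),\ y\bigr),$$
with $k\ge1$ and $Z$ a non-zero polynomial map. Apply Lemma \ref{scaling} with $S_\eps(x,y)=(x,\eps y)$ and $Y=(y^kZ(x),0)$. It gives $Z=0$, a contradiction.

Thus $h=\Id$ on $E_0=V^+$. Replacing $\sigma(t)$ by $\sigma(t^{-1})$ in Section 2 exchanges $V^+$ and $V^-$, so $h=\Id$ on $V^-$ too. If one of these subspaces is $\{O\}$, the proof is complete.

\smallskip
\emph{Step 2: the mixed monomials.} Given a monomial $z^K$ in the $j$-th coordinate of $h$, put
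$$K^+=\sum_{w_i>0}w_iK_i,\qquad K^-=\sum_{w_i<0}|w_i|K_i.$$
Then $K^+-K^-=w_j$. Call $\min(K^+,K^-)$ the \emph{order} of the monomial. There are finitely many monomials of each order. Those of order zero only involve variables whose weights have the sign of $w_j$, so by Step 1 they add up to the identity. Assume that $h\ne\Id$. Let $k\ge1$ be the least positive order which occurs, and let $Y\ne0$ be the sum of the terms of order $k$.

Let $S_\eps$ be the identity on $V^+$, and multiply each coordinate $z_i$ of $V^-$ by $\eps^{|w_i|}$. Passing from $h$ to $S_\eps^{-1}\circ h\circ S_\eps$ multiplies our monomial by $\eps^{K^-}$ if $w_j>0$, and by $\eps^{K^--|w_j|}=\eps^{K^+}$ if $w_j<0$. In both cases the exponent is the order. Since the Taylor series of $h$ converges on the neighbourhood $\Omega'$ of $V^+$, we get
$$S_\eps^{-1}\circ h\circ S_\eps=\Id+\,\eps^kY+O(\eps^{k+1})$$
locally uniformly on $\C^m$. The restriction of $\psi$ to $V^+$ is a gauge, by Step 1 and Lemma \ref{finite}. So Lemma \ref{scaling} shows that the components of $Y$ along $V^+$ vanish.

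Replacing $\sigma(t)$ by $\sigma(t^{-1})$ does not change the order of any monomial, and hence does not change $Y$. Therefore the components of $Y$ along $V^-$ vanish as well. So $Y=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
We first exclude a rotation curve $\gamma$ through $p$. In the three cases $f$ is holomorphic, so $f^N(\gamma(t))=\gamma(\lambda t)$ on all of $\C$.

In case (ii), every point of $\gamma(\C)$ has a bounded two-sided orbit. So $\gamma$ is bounded, which contradicts Liouville's theorem.

In the two other cases, associate with a smooth closed real $(1,1)$-form $\omega$ the characteristic function
$$\mathcal T_\omega(r)=\int_0^r\frac{\dd\rho}{\rho}\int_{|t|<\rho}\gamma^*\omega,\qquad r\ge1.$$
By Jensen's formula, it depends only on the class of $\omega$, up to a bounded term. It is unbounded for a K\"ahler class. It is bounded below for the class of an effective divisor which does not contain $\gamma(\C)$. Since $|\lambda|=1$, we have $\mathcal T_{(f^N)^*\omega}=\mathcal T_\omega$. Hence $\mathcal T_\omega$ is bounded whenever the class of $\omega$ is an eigenvector of $f^*$ with positive eigenvalue different from $1$.

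In case (i) this applies to the Fubini--Study form, which is absurd. In case (iii) there are two such eigenvectors $\theta^+$ and $\theta^-$ whose sum is big and nef [C]. This sum is an ample class plus the class of an effective real divisor, and $\gamma(\C)$ must lie in the support of that divisor. The Zariski closure of $\gamma(\C)$ is then an $f^N$-invariant algebraic curve through $p$, against the hypothesis.

The first assertion now follows from Theorem \ref{Main}. For the second, suppose that $f$ is linearizable and has a non-trivial Jordan block with eigenvalue $\lambda\in S^1$. If $\lambda$ has infinite order, restricting the linearization to the subspace of this block contradicts Theorem \ref{Elliptic}. If $\lambda^N=1$, the algebraic set of fixed points of $f^N$ has positive dimension at $p$. This is excluded by hypothesis in case (iii), and in cases (i) and (ii) that set is finite.
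\end{proof}

\section{Resonant saddles}

At a saddle the unstable manifold is an entire curve, so the radius of extension gives no information. We use instead the growth of the normalizing map. We need the following facts on a H\'enon map $f$ of degree $d$ [FM, BS1]:
\begin{itemize}
\item[-] the Jacobian of $f$ is constant;
\item[-] the set of points with bounded two-sided orbit is compact;
\item[-] the function $G^+=\lim_{l\to\infty}d^{-l}\log^+\|f^l\|$ vanishes only at points with bounded forward orbit.
\end{itemize}
The iterates of $f$ are H\'enon maps, and $f^{-1}$ is linearly conjugate to one.

We also need a mean value inequality for small exponents, due to Hardy--Littlewood and Fefferman--Stein [FS]. We include its short proof.

\begin{lemma}\label{mean}
Let $v\ge0$ be subharmonic near the closure of $D=\{|\xi|<R\}$, and let $0<\kappa<1$. Then
$$\sup_{\xi\in D}\,(R-|\xi|)^2\,v(\xi)^\kappa\le C_\kappa\int_Dv^\kappa.$$
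\end{lemma}

\begin{proof}
Put $S=\sup_D(R-|\xi|)^{2/\kappa}v(\xi)$, which is finite. Given $\xi\in D$, let $r=(R-|\xi|)/2$. On the disc of centre $\xi$ and radius $r$ we have $v\le Sr^{-2/\kappa}$. The mean value inequality gives
$$v(\xi)\le\frac{(Sr^{-2/\kappa})^{1-\kappa}}{\pi r^2}\int_Dv^\kappa=\frac{S^{1-\kappa}}{\pi r^{2/\kappa}}\int_Dv^\kappa.$$
Therefore $S\le\pi^{-1}2^{2/\kappa}S^{1-\kappa}\int_Dv^\kappa$, which is the assertion.
\end{proof}

\begin{theorem}\label{Saddle}
Let $p$ be a saddle of a H\'enon map $f$ whose Jacobian is not a root of unity. If $f$ is holomorphically conjugate near $p$ to a normal form $g$, then $g$ is linear.
\end{theorem}

\begin{proof}
Write $f\circ\Phi=\Phi\circ g$. If there are no resonances there is nothing to prove. Otherwise $\lambda_1^a\lambda_2^b=1$ for some positive integers $a$ and $b$. We have $a\ne b$ by hypothesis, so $|\lambda_1\lambda_2|\ne1$.

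It suffices to prove that $g^N$ is linear for some integer $N\ne0$. Indeed, $\Lambda^{-1}\circ g$ is then tangent to the identity and of finite order, so it is the identity. Replacing $f$ by a positive or negative iterate, we may thus assume that
$$\lambda_1=q^\alpha,\qquad\lambda_2=q^{-\beta},\qquad|q|>1,\qquad\nu:=\beta-\alpha>0,$$
with $\alpha$ and $\beta$ coprime positive integers. Let $d\ge2$ be the degree of $f$.

\smallskip
\emph{Step 1: the Jacobian identity.} The normal form is
$$g(x,y)=(\lambda_1xA(u),\ \lambda_2yB(u)),\qquad u=x^\beta y^\alpha,\quad A(0)=B(0)=1.$$
Substitute $(x,y)=(\zeta^\alpha,s\zeta^{-\beta})$, so that $u=s^\alpha$. Put
$$m(s)=A(s^\alpha)^{1/\alpha},\qquad\phi(s)=sB(s^\alpha)m(s)^\beta,\qquad F_s(\zeta)=\Phi(\zeta^\alpha,s\zeta^{-\beta}),$$
where $m(0)=1$. Then $g$ becomes $(\zeta,s)\mapsto(q\,m(s)\zeta,\phi(s))$, and
\begin{equation}\label{func}
f(F_s(\zeta))=F_{\phi(s)}(q\,m(s)\zeta).
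\end{equation}
Fix $\rho>|q|$. After a dilation of $(x,y)$, we may assume that $F_s(\zeta)$ is holomorphic and bounded for $1/\rho<|\zeta|<\rho$ and small $s$, and that \eqref{func} holds near $|\zeta|=1$.

We have $\dd x\wedge\dd y=\alpha\zeta^{-\nu-1}\,\dd\zeta\wedge\dd s$, and the Jacobian of $f$ is $q^{-\nu}$. So the function $J(\zeta,s)=(\det\dd\Phi)(\zeta^\alpha,s\zeta^{-\beta})$ satisfies
$$J(q\,m(s)\zeta,\phi(s))\,\phi'(s)=m(s)^\nu J(\zeta,s).$$
Let $J_0(s)$ be the constant term of its Laurent series in $\zeta$. Then $J_0(0)\ne0$ and
\begin{equation}\label{jac}
m(s)^\nu=\phi'(s)\,\frac{J_0(\phi(s))}{J_0(s)}.
\end{equation}
If $\phi=\Id$, then $m=1$, so $A=B=1$ and we are done. From now on we suppose that
$$\phi^{-1}(s)=s-\frac ck\,s^{k+1}+O(s^{k+2}),\qquad c\ne0,\quad k\ge1,$$
and we seek a contradiction.

Choose $\eps>0$ so small that, on $\{|s|\le2\eps\}$, all the statements above hold, $\phi$ and $\phi^{-1}$ are defined and injective, $J_0\ne0$, and $1<|q\,m(s)|<\rho$. The letter $C$ denotes constants which depend only on these data.

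\smallskip
\emph{Step 2: the Laurent coefficients.} Write $F_s(\zeta)=\sum_{j\in\Z}a_j(s)\zeta^j$. The $a_j$ are holomorphic, and $\|a_j(s)\|\le C$ for $|s|<\eps$.

Suppose that the points $s_i=\phi^{-i}(s)$ lie in $\{|s|<\eps\}$ for $0\le i\le n$, and put $\mu=q^nm(s_1)\cdots m(s_n)$. Applying \eqref{func} $n$ times, we see that $F_s$ extends holomorphically to a neighbourhood of $\{1\le|\zeta|\le|\mu|\}$, and that
$$F_s(\mu\zeta)=f^n(F_{s_n}(\zeta))\qquad\text{for }|\zeta|=1.$$
The right-hand side has norm at most $\exp(Cd^n)$. By Cauchy's estimate, $\|a_j(s)\|\le|\mu|^{-j}\exp(Cd^n)$. By \eqref{jac} the product defining $\mu$ telescopes, and
$$|\mu|^{-1}\le C\,|q|^{-n}\,|(\phi^{-n})'(s)|^{1/\nu}.$$

For $j\ge d$, define $n=n(j)$ by $d^n\le j<d^{n+1}$. Consider the subharmonic functions
$$v_j(\xi)=\frac1j\log\|a_j(s)\|+n\log|q|,\qquad\text{where}\quad s=(cn)^{-1/k}\xi.$$
For large $j$ they are defined on any given disc. We have shown that
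\begin{equation}\label{crude}
v_j(\xi)\le Cn
\end{equation}
always, and that
\begin{equation}\label{fine}
v_j(\xi)\le C+\frac1\nu\log|(\phi^{-n})'(s)|
\end{equation}
whenever $|s_i|<\eps$ for $0\le i\le n$.

\smallskip
\emph{Step 3: the backward orbits.} For $\xi\ne0$ put
$$U_i=\frac1{c\,s_i^k},\qquad\eta=\eta(\xi)=\min\bigl\{1,\ \dist(\xi^{-k},[-1,0])\bigr\}.$$
Then $U_0=n\xi^{-k}$, and $|U_0+i|\ge n\eta$ for $0\le i\le n$. As long as $|s_i|<\eps$, we have
$$|U_{i+1}-U_i-1|\le C|U_i|^{-1/k},\qquad
\log|(\phi^{-1})'(s_i)|=-\frac{k+1}k\re\frac1{U_i}+O\bigl(|U_i|^{-1-1/k}\bigr).$$

Suppose that $n\eta^{k+1}\ge C_1$, where $C_1$ is a sufficiently large constant. Induction on $i\le n$ gives
\begin{equation}\label{orbit}
|U_i-U_0-i|\le C\,i\,(n\eta/2)^{-1/k}\le n\eta/2.
\end{equation}
Indeed, at each stage \eqref{orbit} yields $|U_i|\ge n\eta/2\ge C_1/2$, and hence $|s_i|<\eps$. Summing the logarithms of the derivatives and using \eqref{fine}, we obtain $v_j(\xi)\le C/\eta$.

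If instead $n\eta^{k+1}<C_1$, we use \eqref{crude}. So in all cases
\begin{equation}\label{dominate}
v_j(\xi)\le C\,\eta(\xi)^{-k-1}.
\end{equation}

Now fix $\xi$ with $\eta(\xi)>0$, and let $j\to\infty$. By \eqref{orbit}, $U_i/n=\xi^{-k}+i/n+o(1)$ uniformly in $i\le n$. Therefore
$$\log|(\phi^{-n})'(s)|\longrightarrow-\frac{k+1}k\re\int_0^1\frac{\dd\tau}{\xi^{-k}+\tau}=-\frac{k+1}k\log|1+\xi^k|,$$
and \eqref{fine} gives
\begin{equation}\label{limit}
\limsup_{j\to\infty}v_j(\xi)\le C-\frac{k+1}{k\nu}\log|1+\xi^k|.
\end{equation}

\smallskip
\emph{Step 4: $v_j(0)\to-\infty$.} The function $\eta$ equals $1$ near the origin, and it vanishes exactly on the $k$ half-lines $\{\xi^k\in(-\infty,-1]\}$. On each bounded set it is at least a constant times the distance to these half-lines. So $\eta^{-1/2}$ is locally integrable.

Apply Lemma \ref{mean} to $\max(v_j,0)$, with $\kappa=1/(2k+2)$. By \eqref{dominate}, the $v_j$ are uniformly bounded above on each compact set. We may therefore use Fatou's lemma on the circle $\{|\xi|=M\}$, for $M>1$. The mean value inequality and \eqref{limit} give
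$$\limsup_{j\to\infty}v_j(0)\le C-\frac{k+1}\nu\log M,$$
with $C$ independent of $M$. Letting $M\to\infty$, we conclude that $v_j(0)\to-\infty$.

\smallskip
\emph{Step 5: the unstable manifold.} The map $F_0(\zeta)=\Phi(\zeta^\alpha,0)=\sum_{j\ge0}a_j(0)\zeta^j$ is non-constant. It satisfies $F_0(q\zeta)=f(F_0(\zeta))$, so it is entire.

Fix an integer $r\ge1$. By Step 4 there is $j_r$ such that $\|a_j(0)\|\le|q|^{-j(n(j)+r+1)}$ for $j\ge j_r$. For these $j$ and for $|\zeta|\le|q|^l$,
$$\|a_j(0)\zeta^j\|\le|q|^{ji},\qquad\text{where}\quad i=l-r-1-n(j).$$
The terms with $i<0$ have a bounded sum. There are at most $d^{l-r}$ terms with $i\ge0$, and for them $ji\le d^{l-r}\,i\,d^{-i}\le d^{l-r}$. The terms with $j<j_r$ form a fixed polynomial. Hence
$$\limsup_{l\to\infty}\ d^{-l}\max_{|\zeta|\le|q|^l}\log^+\|F_0(\zeta)\|\le d^{-r}\log|q|.$$

Since $r$ is arbitrary and $f^l(F_0(\zeta))=F_0(q^l\zeta)$, we get $G^+\circ F_0=0$ on the unit disc, and then on $\C$ by invariance. So all the points of $F_0(\C)$ have bounded forward orbits. Their backward orbits converge to $p$. Thus $F_0$ is bounded, which contradicts Liouville's theorem.
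\end{proof}

\section{Normalization of H\'enon maps}

It remains to consider the case where exactly one eigenvalue is a root of unity. The following lemma is presumably well known.

\begin{lemma}\label{curve}
A H\'enon map has no invariant germ of smooth complex curve through a fixed point whose multiplier along the curve is a root of unity.
\end{lemma}

\begin{proof}
Consider the space of all germs of smooth complex curves at points of $\C^2$, with the topology in which the germs of any given curve form an open set. It is Hausdorff by the identity principle. Its connected components are Riemann surfaces immersed in $\C^2$, so they are not compact. The automorphism $f$ acts holomorphically on this space.

Suppose that there is a germ as in the statement, and let $S$ be its component. Some iterate $f^N$ is an automorphism of $S$ with a fixed point of multiplier $1$. The universal covering of $S$ is the disc or the plane, so $f^N$ is the identity on $S$. But the fixed points of $f^N$ form a compact algebraic subset of $\C^2$, which is finite.
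\end{proof}

\begin{proof}[Proof of Theorem \ref{Henon}]
Suppose that $f$ is holomorphically conjugate near $p$ to a normal form $g$, and that $p$ is neither attracting nor repelling.

\emph{Case 1: $p$ is a saddle.} By Theorem \ref{Saddle}, either (b) or (c) holds.

\emph{Case 2: $p$ is elliptic.} By Corollary \ref{Cor}, (c) holds.

\emph{Case 3: $\lambda_1$ is a root of unity and $\lambda_2$ is not.} No monomial $x^i$ is resonant in the second coordinate, so $\{y=0\}$ is invariant under $g$. Lemma \ref{curve} excludes this case.

\emph{Case 4: $\lambda_1$ has modulus one and infinite order, and $|\lambda_2|\ne1$.} There are no resonances, so $g$ is linear and diagonal, and (c) holds.

Up to the order of the eigenvalues, these are all the cases.

\smallskip
Conversely, (c) obviously implies normalizability, and so does (a) by Theorem \ref{PD}. Assume (b), and let $\delta=\lambda_1\lambda_2$ have order $N$. Take the coordinates given by Theorem \ref{Moser} for $f^N$. The map $f$ commutes with the normal form $f^N$. By the uniqueness of the Jordan decomposition on each space of jets, it also commutes with $\Lambda^N$. Therefore
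$$f(x,y)=(\lambda_1xA(u),\ \lambda_2yB(u)),\qquad u=xy,\quad A(0)=B(0)=1.$$
The Jacobian of this map is $\delta\,(uAB)'$ and is constant, so $AB=1$. Conjugating by $(xe^{c(u)},ye^{-c(u)})$ adds $c(\delta u)-c(u)$ to $\log A(u)$. Since $\delta$ has finite order, a convergent series $c$ removes from $\log A$ all the powers $u^j$ with $\delta^j\ne1$. The resulting map is in normal form.

The last assertion of the theorem follows from Theorem \ref{RR}. Note that the fixed points of a H\'enon map with algebraic coefficients are isolated, so their eigenvalues are algebraic.
\end{proof}

\section{Final remarks}

\begin{remark}
The hypotheses of Theorem \ref{Main} cannot be dropped. Let $\lambda$ have modulus one and infinite order. The automorphism $(\lambda x,\lambda^2y+x^2)$ of $\C^2$ is in normal form and is not linearizable; here $\{x=0\}$ is a rotation curve. Roots of unity must be excluded too. If $\lambda$ satisfies the Brjuno condition, the endomorphism $(\lambda x+x^2,y+y^2)$ of $\PP^2$ is holomorphically conjugate near $O$ to the non-linearizable normal form $(\lambda x,y+y^2)$.
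\end{remark}

\begin{remark}
Theorem \ref{Elliptic} also applies when the eigenvalues have different moduli. A normal form preserves the sum of the generalized eigenspaces whose eigenvalues have modulus one. Suppose that a map as in Corollary \ref{Cor} is holomorphically normalizable at $p$, and that no eigenvalue is a root of unity. Then it has a holomorphic centre manifold through $p$, on which it is conjugate to a diagonal rotation.
\end{remark}

Let us compare our results with those recalled in the Introduction. Theorem \ref{Yoccoz} provides one non-linearizable germ for each neutral Jordan block. Corollary \ref{Cor} says that every endomorphism of $\PP^n$ and every regular automorphism having such a block is an example. For area preserving H\'enon maps it shows that the Birkhoff transformation diverges at every elliptic point where the Birkhoff normal form is not linear, a phenomenon found by Moser [M2] for particular maps. We say nothing on the convergence of the normal form itself, which is a different problem [K].

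For these maps, the linearization theorems of [R1, R2] therefore settle the whole normalization problem at the elliptic points to which they apply. For instance, let $p$ be an elliptic quasi-Brjuno fixed point of order $s$, in the sense of [R1], of a map as in Corollary \ref{Cor}. Then the map is holomorphically normalizable at $p$ if and only if it has an osculating manifold of codimension $s$ on which it is holomorphically linearizable.

Both of our proofs end by producing an entire curve which cannot exist. The use of Liouville's theorem in this way goes back to Ushiki's proof [U] that entire automorphisms have no saddle connections. The use of potential theory in divergence problems is due to Ilyashenko and P\'erez-Marco (see [PM]), who apply it in a parameter space, whereas here it is applied in the phase space of a single map.

Two questions are left open. The first is the normalization of H\'enon maps at parabolic points, where the group $T$ is finite and there is no circle action to use. The second is whether case (c) of Theorem \ref{Henon} ever occurs when $\lambda_1^a\lambda_2^b=1$ with $a,b\ge1$. This question arises in the classification of rotation domains of Bedford and Smillie [BS2], and our methods do not decide it.

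\end{document}
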